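\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\pp}{\mathfrak p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Dsf}{\mathsf D}
\newcommand{\up}[1]{{{}^{#1}\!}}
\newcommand{\bsy}{{\boldsymbol y}}
\newcommand{\dtensor}[1]{\otimes^{\mathsf L}_{#1}}
\newcommand{\vphi}{\varphi}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\lind}{ld}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\edim}{edim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
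\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title[Veronese pieces and the first Frobenius]{Veronese pieces, the first Frobenius pushforward, and the detection of Koszul algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be a standard graded $k$-algebra with an endomorphism that multiplies degrees by $d\ge 2$, such as the Frobenius. We prove that every non-zero finitely generated graded module over the Veronese ring $R^{(d)}$, viewed over $R$, has the same partial regularities as $k$ up to a bounded error. Thus any one such module detects the Koszul property, which answers a question of Nguyen and Vu. For the Frobenius we also show that the first pushforward of the Koszul complex of any module is a direct sum of shifts of $k$. This gives an exact formula for its Betti numbers, and shows that the first Frobenius pushforward of an $F$-finite noetherian ring generates the bounded derived category. Finally, we prove that a local ring whose residue field has finite linearity defect is Koszul, answering a question of Herzog and Iyengar.
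\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

The minimal free resolution of the residue field records much of the structure of a local or graded ring. It is a recurring problem to find other modules that record this structure equally well. We study the problem for the Koszul property and for modules obtained from the Frobenius.

Let $(R,\mm,k)$ be a standard graded algebra over a field $k$. For a complex $M$ of graded $R$-modules put
\[
t^R_i(M)=\sup\{j:\Tor^R_i(k,M)_j\ne0\},\qquad
\reg^{\le i}_RM=\sup_{a\le i}\{t^R_a(M)-a\}.
\]
The supremum of the partial regularities $\reg_R^{\le i}M$ is the regularity $\reg_RM$, and $R$ is \emph{Koszul} if $\reg_Rk=0$. Over a Koszul algebra every finitely generated graded module has finite regularity, by Avramov and Eisenbud \cite{AE}. Conversely, Avramov and Peeva \cite{AP} proved that $\reg_Rk<\infty$ forces $R$ to be Koszul.

In characteristic $p>0$, write $\phi$ for the Frobenius, $q=p^e$, and $\up{\phi^e}M$ for the restriction of $M$ along $\phi^e$. Theorems of Kunz \cite{K}, Rodicio \cite{Rod}, and Avramov, Hochster, Iyengar and Yao \cite{AHIY} show that these modules detect regular rings. In the graded case $\up{\phi^e}M$ is the direct sum of its \emph{Veronese pieces}
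\[
V_u(M)=\bigoplus_{j\in\Z}M_{jq+u}\qquad(0\le u<q),
\]
where $M_{jq+u}$ is given degree $j$. Nguyen and Vu \cite[Theorem 1.1]{NV} proved, for $F$-finite $k$, that $R$ is Koszul if $\reg_R\up{\phi^e}M<\infty$ for some finitely generated graded $R$-module $M\neq0$. In \cite[Theorem 1.2]{NV} they extended this to every endomorphism $\psi$ of \emph{order} $d\ge2$, meaning that $\psi(R_j)\subseteq R_{dj}$ for all $j$. Their argument iterates $\psi$ and uses all the pieces of $M$ together. They asked whether the single piece $V_0(R)=R^{(q)}$ already detects the Koszul property \cite[Question 7.4]{NV}.

Our main result shows that any module over the Veronese ring does, and it determines the growth of the shifts when $R$ is not Koszul. We write $\widehat\psi\colon R\to R^{(d)}$ for the degree-preserving map induced by $\psi$, and $K[\bsy;M]$ for a Koszul complex. The regularity $\reg_{\widehat\psi}$ is recalled in Section \ref{background}.

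\begin{thm}
\label{main1}
Let $R$ be a standard graded algebra over any field $k$, let $\psi$ be an endomorphism of $R$ of order $d\ge2$, and let $M\neq0$ be a finitely generated graded $R^{(d)}$-module. Let $\bsy$ be a finite sequence of linear forms of $R^{(d)}$ such that $R^{(d)}/(\psi(\mm),\bsy)$ is artinian. Then there is a constant $C$ such that
\[
\bigl|\reg_R^{\le i}K[\bsy;M]-\reg_R^{\le i}k\bigr|\le C\qquad\text{for all } i\ge0,
\]
where $R$ acts through $\widehat\psi$. In particular, $\reg_{\widehat\psi}M<\infty$ if and only if $R$ is Koszul.
\end{thm}

For $\psi=\phi^e$ one can take $\bsy$ empty, and then the theorem compares $M$ itself with $k$. The case $M=R^{(q)}$ answers the question above.

When all the pieces of a Frobenius pushforward are kept together, there is an exact statement. Write $K^M$ for the Koszul complex of $M$ on a minimal set of generators of $\mm$, homogeneous in the graded case. Avramov, Iyengar and Miller \cite[Theorem 6.2.2]{AIM} showed that $\up{\phi^e}K^M$ is isomorphic to its homology for large $e$. Ballard, Iyengar, Lank, Mukhopadhyay and Pollitz \cite[Theorem 2.1]{BILMP} proved this for $p^e>\edim R-\depth R$; see also \cite[Corollary 4.1.12]{BBST}. We remove the restriction on $e$.

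\begin{thm}
\label{main2}
Let $(R,\mm,k)$ be a noetherian local ring, or a standard graded algebra, of characteristic $p>0$. For every complex $M$ of (graded) $R$-modules and every $e\ge1$, there is an isomorphism in the (graded) derived category of $R$
\[
\up{\phi^e}K^M\simeq\bigoplus_{a\in\Z}\Sigma^aH_a(\up{\phi^e}K^M).
\]
\end{thm}

The homology on the right is annihilated by $\mm$, so it is a direct sum of shifts of $k$. Below, $P^R_N(t,z)=\sum\beta^R_{ij}(N)t^iz^j$ denotes the graded Poincar\'e series.

\begin{cor}
\label{main_cor}
\begin{enumerate}[\rm(i)]
\item Let $R$ be standard graded over an $F$-finite field $k$, let $Q=\Sym_kR_1$, and let $M\ne0$ be a finitely generated graded $R$-module. For all $e\ge1$ and $i\ge0$,
\begin{gather*}
P^R_{\up{\phi^e}K^M}(t,z)=[k:k^q]\,P^R_k(t,z)\sum_{a,m}\beta^Q_{am}(M)\,t^az^{\lfloor m/q\rfloor},\\
\reg_R^{\le i}\up{\phi^e}M\ \ge\ \reg_R^{\le i}k+\lfloor t_0^R(M)/q\rfloor .
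\end{gather*}
\item Let $R$ be any $F$-finite noetherian ring, and let $M\in\Dsf^{\mathsf b}(\operatorname{mod}R)$ have full support. Then $\up{\phi}M$ generates $\Dsf^{\mathsf b}(\operatorname{mod}R)$ as a thick subcategory.
\end{enumerate}
\end{cor}

The inequality in (i) is an equality for $M=k$. Part (ii) with $M=R$ answers a question from the introduction of \cite{BILMP}, where it is proved for locally complete intersections and for certain Veronese rings.

Over a local ring, the role of regularity is played by the linearity defect $\lind_R$ of Herzog and Iyengar \cite{HI}, and $R$ is called Koszul if $\lind_Rk=0$. A local version of the results above requires an analog of the Avramov--Peeva theorem, which was asked for in \cite[1.14]{HI}. It was known for standard graded algebras \cite[1.13]{HI}, for complete intersections and Golod rings with Cohen--Macaulay associated graded ring \cite{S}, and when $\mm^4=0$ \cite{AM1}. We prove it in general and in every characteristic.

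\begin{thm}
\label{main3}
Let $(R,\mm,k)$ be a noetherian local ring. If $\lind_Rk<\infty$, then $\lind_Rk=0$.
\end{thm}

The three proofs are independent. For Theorem \ref{main1} we do not iterate $\psi$. We show in Section \ref{slant} that a single Veronese step strictly lowers $\sup_i t_i^R(k)/i$ unless $R$ is Koszul. Theorem \ref{main2} rests on Section \ref{pullback}, where a minimal complex is lifted to a universal multigraded simplicial ring. There the obstructions to splitting its Frobenius pullback lie in groups that vanish. These two proofs are completed in Section \ref{proofs}. Theorem \ref{main3} is proved in Section \ref{local} by a trace argument over the Hopf algebra $\Ext_R(k,k)$. That section also states what remains open.

\section{Preliminaries}
\label{background}

\subsection*{Graded complexes}
Let $(R,\mm,k)$ be standard graded. We write $\Sigma$ for the homological shift and use the convention $\sup\emptyset=-\infty$. If $C$ is a complex of graded $R$-modules with $C_a=0$ for $a<0$, the two hyperhomology spectral sequences give
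\begin{equation}
\label{hyper}
t_i^R(C)\le\max_{0\le a\le i}t^R_{i-a}(C_a),\qquad
t_i^R(C)\le\max_{0\le a\le i}t^R_{i-a}(H_a(C)).
\end{equation}
If a graded module $H$ is annihilated by a power of $\mm$ and vanishes in degrees above $j$, its $\mm$-adic filtration gives
\begin{equation}
\label{length}
t_i^R(H)\le t_i^R(k)+j.
\end{equation}

\subsection*{Regularity}
Let $\vphi\colon(R,\mm,k)\to(S,\nn,l)$ be a degree-preserving ring homomorphism of standard graded algebras, and let $M$ be a finitely generated graded $S$-module. Choose linear forms $\bsy$ in $S$ such that $S/(\mm S+\bsy S)$ is artinian. The \emph{regularity of $M$ over $\vphi$} is $\reg_\vphi M=\reg_RK[\bsy;M]$. By \cite[Theorem 4.7]{NV} it does not depend on $\bsy$ and agrees with the definition given there.

The \emph{slant} of $R$, introduced by Backelin, is
\[
\sigma(R)=\sup\bigl(\{1\}\cup\{t_i^R(k)/i:i\ge1\}\bigr).
\]
It is finite (see \cite[Section 3]{LSV}), and it equals $1$ exactly when $R$ is Koszul.

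\subsection*{Deviations}
We use the following facts from \cite[Sections 6.3, 7.1 and 7.2]{Avr}; see \cite{AP} for the graded setting. The acyclic closure $R\langle X\rangle$ of $k$ is a minimal free resolution of $k$ and a DG algebra. If $\eps_{ij}$ is the number of its variables of homological degree $i$ and internal degree $j$, then
\begin{equation}
\label{product}
P^R_k(t,z)=\prod_{i\text{ odd},\,j}(1+t^iz^j)^{\eps_{ij}}\prod_{i\text{ even},\,j}(1-t^iz^j)^{-\eps_{ij}}.
\end{equation}
Here $\eps_{ij}=0$ for $j<i$, and $\eps_{1j}=0$ for $j\neq1$.

Let $Q=\Sym_kR_1$. The \emph{minimal model} is a quasi-isomorphism of DG algebras $Q[Y]\to R$ with decomposable differential. The set $Y=\bigcup_{n\ge1}Y_n$ consists of polynomial variables in even homological degrees and exterior variables in odd ones. The set $Y_n$ has $\eps_{n+1,j}$ variables of internal degree $j$. For $n\ge1$, the DG algebras $k[Y_{\ge n}]=Q[Y]/(Q_1,Y_{<n})$ and $R\langle X_{\le n}\rangle$ have isomorphic homology algebras.

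\subsection*{Simplicial rings}
A \emph{simplicial ring} here is a simplicial commutative $\Fp$-algebra, considered up to weak equivalence. Over such a ring $A$, modules are objects of the derived category $\Dsf(A)$, and tensor products, duals and symmetric powers are derived. A module $W$ is \emph{connective} if $\pi_sW=0$ for $s<0$. We use the following facts; see \cite[Chapter I]{I} and \cite[Sections 25.1 and 25.2]{L}.

\begin{enumerate}[\quad\rm(S1)]
\item For connective $W$, the algebra $\Sym_AW=\bigoplus_m\Sym^m_AW$ is free on $W$: maps of $A$-algebras $\Sym_AW\to A'$ correspond to maps of $A$-modules $W\to A'$. Its formation commutes with base change.
\item A triangle $W'\to W\to W''\to$ of connective modules gives a finite filtration of $\Sym^m_AW$ with quotients $\Sym_A^aW'\otimes_A\Sym_A^{m-a}W''$.
\item If $d,m\ge1$, then $\pi_s\Sym^m_{\Fp}(\Sigma^d\Fp)=0$ for $s<d+m-1$. This follows from the d\'ecalage formula $\Sym^m(\Sigma W)\simeq\Sigma^m\bigwedge^mW$.
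\item The Frobenius, applied in each simplicial degree, is natural in $A$. Hence the pullback $\phi^*\colon\Dsf(A)\to\Dsf(A)$ commutes with base change.
\end{enumerate}

All these constructions are performed degreewise on simplicial resolutions. They therefore apply in the presence of an additional grading by an abelian group, which we call \emph{weight}, and they commute with forgetting it. We write $W\langle\lambda\rangle$ for $W$ with all weights raised by $\lambda$. Since the Frobenius multiplies weights by $p$, we have $\phi^*(A\langle\lambda\rangle)=A\langle p\lambda\rangle$.

\section{The slant of Veronese subrings}
\label{slant}

In this section $R$ is a standard graded $k$-algebra, and we keep the notation for its acyclic closure and minimal model.

\subsection*{Even deviations}
We first show that the even deviations determine the slant. The method is the one used by Avramov to prove non-vanishing of deviations; compare \cite[Section 7.3]{Avr} and \cite{AP}. The next lemma is known, and we include its short proof.

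\begin{lem}
\label{nilpotent}
For $n\ge1$, every class of positive homological degree in $H(k[Y_{\ge n}])$ is nilpotent.
\end{lem}

\begin{proof}
We may argue with $T'=R\langle X_{\le n}\rangle$. The Koszul complex $K=R\langle X_1\rangle$ has no homology in internal degrees $\ge s$, for some $s$. The DG ideal $J\subseteq K$ spanned by these degrees is therefore acyclic. As $T'$ is semifree over $K$, the complex $JT'\cong J\otimes_KT'$ is acyclic too, and it contains $\mm^sT'$.

A cycle of positive degree in $T'$ is a boundary in the minimal complex $R\langle X\rangle$. So it lies in $T'\cap\mm R\langle X\rangle=\mm T'$. Its $s$-th power is then a cycle of $JT'$, hence a boundary.
\end{proof}

\begin{prop}
\label{even}
If $1\le\tau<\sigma(R)$, then $\eps_{mj}\neq0$ for some even $m$ and some $j>\tau m$. For any such pair,
\begin{equation}
\label{periodic}
\beta^R_{a+m,\,b+j}(k)\ge\beta^R_{ab}(k)\qquad\text{for all }a,b.
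\end{equation}
\end{prop}

\begin{proof}
By \eqref{product} there is a pair $(i,w)$ with $\eps_{iw}\neq0$ and $w>\tau i$; necessarily $i\ge2$. If $i$ is even, take $(m,j)=(i,w)$.

Suppose $i$ is odd. Put $n=i-1$ and choose $v\in Y_n$ of internal degree $w$. It is a polynomial variable, and it is a cycle in $k[Y_{\ge n}]$. Let $\rho\colon k[Y_{\ge n}]\to k[v]$ be the algebra map that sends all the other variables to zero. By Lemma \ref{nilpotent} some power of $v$ is a boundary, so $\rho\partial\neq0$. By the Leibniz rule, $\rho\partial(v')\neq0$ for some variable $v'$.

Thus $\rho\partial(v')$ is a non-zero multiple of a power $v^s$, and $s\ge2$ because $\partial$ is decomposable. The bidegree of $v'$ is $(sn+1,sw)$, so $\eps_{sn+2,sw}\neq0$. The number $m=sn+2$ is even and at most $si$. Hence $j=sw>\tau m$.

Finally, by \eqref{product} the series $(1-t^mz^j)P^R_k(t,z)$ has non-negative coefficients. This is \eqref{periodic}.
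\end{proof}

\begin{rem}
If $R$ is not a polynomial ring, then $k$ has infinite projective dimension, and \eqref{periodic} gives $t_i^R(k)\ge\lfloor i/m\rfloor j$ for all $i$. It follows that $\lim_i t_i^R(k)/i=\sigma(R)$. Limbu, \c{S}ega and Vraciu \cite{LSV} proved this equality for Golod quotients of polynomial rings and of quadratic complete intersections.
\end{rem}

\subsection*{One Veronese step}
Backelin \cite{B} bounded the rate of Veronese subrings; see also \cite{AM2} and \cite{BCR}. His bound involves rounding up, whereas we need a strict decrease even when the slant is close to $1$. For $d\ge3$ a variant of the known argument suffices. The case $d=2$ needs the minimal model.

\begin{thm}
\label{veronese}
Put $\sigma=\sigma(R)$. Then
\[
\sigma(R^{(2)})\le\max\Bigl\{1,\frac{2\sigma}3\Bigr\},\qquad
\sigma(R^{(d)})\le1+\frac{2(\sigma-1)}d\quad\text{for }d\ge3.
\]
In particular, for every $d\ge2$ either $\sigma(R^{(d)})=1$ or $\sigma(R^{(d)})<\sigma(R)$.
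\end{thm}

\begin{proof}
Write $S=R^{(d)}$.

\emph{The case $d\ge3$.} Put $\theta=1+2(\sigma-1)/d$. For $0\le u\le d$, consider the $S$-module $V_u=(\mm^u(u))^{(d)}$, which is generated in degree $0$. We prove by induction on $i$ that $t_i^S(V_u)\le\theta i$ for all such $u$. This is clear if $i=0$ or $u=0$, so assume $i,u\ge1$.

Let $F$ be the minimal $R$-free resolution of $\mm^u(u)$. Applying \eqref{length} to $R/\mm^u$, we see that $F_a$ is generated in degrees $j\le t^R_{a+1}(k)-1\le\sigma(a+1)-1$. For $a\ge1$, each such $j$ satisfies
\[
\Bigl\lceil\frac jd\Bigr\rceil\le\frac{\sigma(a+1)+d-2}{d}\le\frac{2\sigma a+(d-2)a}{d}=\theta a.
\]
The complex $F^{(d)}$ resolves $V_u$, and $F_0^{(d)}$ is $S$-free. Moreover $R(-j)^{(d)}=V_{u'}(-\lceil j/d\rceil)$, where $u'=d\lceil j/d\rceil-j$. So \eqref{hyper} and the induction hypothesis give
\[
t_i^S(V_u)\le\max_{1\le a\le i}\{\theta a+\theta(i-a)\}=\theta i.
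\]
Since $V_d(-1)$ is the graded maximal ideal of $S$, we get $t_{i+1}^S(k)\le\theta i+1\le\theta(i+1)$.

\emph{The case $d=2$.} The part $Q[Y]^{(2)}$ of even internal degree is a DG algebra quasi-isomorphic to $S$. Its bar construction therefore computes $\Tor^S(k,k)$. Let $B$ be its underlying algebra, with the differential forgotten, and let $h$ denote the grading that comes from the homological degree of $B$. Filtering the bar construction by $h$ shows that $\Tor_i^S(k,k)$ is a subquotient of $\bigoplus_{b+h=i}\Tor_b^B(k,k)_h$, compatibly with internal degrees.

Divide the variables of $Q[Y]$, including those of $Q$, into the set $Y'$ of those with even internal degree and the set $Y''$ of the rest. Then $B=k[Y']\otimes_kB''$, where $B''$ is the second Veronese subalgebra of $k[Y'']$ with respect to word length. For the grading by word length, $k[Y']$ and $k[Y'']$ are Koszul, being tensor products of polynomial and exterior algebras. Hence $B''$ is Koszul by \cite{BF}. (Only finitely many variables intervene in each internal degree.) Thus $\Tor_b^{k[Y']}(k,k)$ has word length $b$, and $\Tor_b^{B''}(k,k)$ has word length $2b$.

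By the K\"unneth formula we can now count degrees one letter at a time. A variable of bidegree $(n,w)$ contributes $w/2$ to the degree over $S$. It contributes $n+1$ to $b+h$ if it lies in $Y'$, and $n+\frac12$ if it lies in $Y''$. For the variables of $Q$ the ratio of the two contributions is $1$. All other variables have $n\ge1$ and $w\le\sigma(n+1)$, so their ratio is at most
\[
\frac{w}{2n+1}\le\frac{\sigma(n+1)}{2n+1}\le\frac{2\sigma}3.
\]
Therefore $t_i^S(k)\le\max\{1,2\sigma/3\}\,i$.
\end{proof}

\section{Frobenius pullbacks of minimal complexes}
\label{pullback}

The Frobenius of a simplicial ring is zero on the higher homotopy groups; see \cite[Section 11]{BS}. In this section we prove a version of this fact for complexes, which also accounts for all the higher homotopies. Let $e_1,e_2,\dots$ be the standard basis of the weight group $\bigoplus_{j\ge1}\Z$.

\subsection*{A connectivity estimate}

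\begin{lem}
\label{paths}
Let $n_1,\dots,n_N$ be integers. To each pair $(i,j)$ with $\ell_{ij}=n_j-n_i\ge2$ assign an integer $m_{ij}\ge0$, in such a way that
\begin{equation}
\label{flow}
\sum m_{ij}(e_j-e_i)=p(e_b-e_a)
\end{equation}
for some $a$ and $b$. Then
\[
\pi_s\Bigl(\bigotimes_{(i,j)}\Sym_{\Fp}^{m_{ij}}(\Sigma^{\ell_{ij}-1}\Fp)\Bigr)=0\qquad\text{for }s<n_b-n_a.
\]
\end{lem}

\begin{proof}
By (S3), the homotopy groups vanish below $c=\sum_{m_{ij}>0}(\ell_{ij}+m_{ij}-2)$. For $\ell\ge2$ and $m\ge1$ one has $\ell+m-2\ge\frac12\ell\min\{m,2\}$. Also, $\ell_{ij}$ is the number of integers $h$ with $n_i\le h<n_j$. Hence
\[
c\ge\sum_{h\in\Z}\ \frac12\sum_{(i,j):\ n_i\le h<n_j}\min\{m_{ij},2\}.
\]
Fix $h$ with $n_a\le h<n_b$. Apply to \eqref{flow} the linear form that sends $e_j$ to $1$ if $n_j>h$ and to $0$ otherwise. This shows that the numbers $m_{ij}$ in the inner sum add up to $p\ge2$. The inner sum is thus at least $2$ for each such $h$, and so $c\ge n_b-n_a$.
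\end{proof}

\subsection*{The universal complex}

\begin{thm}
\label{free}
Let $R$ be a commutative $\Fp$-algebra and $A$ a simplicial $R$-algebra. Let $P$ be a complex of finite free $R$-modules, with $P_n=0$ for $n<0$, such that $\pi_0(A)\otimes_RP$ has zero differential. Then
\[
A\otimes_R\phi^*P\simeq\bigoplus_{n\ge0}\Sigma^n(A\otimes_R\phi^*P_n)\qquad\text{in }\Dsf(A),
\]
by an isomorphism compatible with the natural maps from $A\otimes_R\phi^*P_0$.
\end{thm}

\begin{proof}
List a basis $v_1,v_2,\dots$ of $P$ so that the homological degrees satisfy $n_1\le n_2\le\cdots$. Let $P^j$ be the subcomplex spanned by $v_1,\dots,v_j$. The cycle $\partial v_j$ defines a triangle
\begin{equation}
\label{cellP}
\Sigma^{n_j-1}R\xrightarrow{\ \alpha_j\ }P^{j-1}\longrightarrow P^j\longrightarrow .
\end{equation}
It suffices to prove that $A\otimes_R\phi^*\alpha_j=0$ for all $j$. Indeed, we can then choose a section $\Sigma^{n_j}A\to A\otimes_R\phi^*P^j$ for each $j$, taking the given basis vector when $n_j=0$. The sum of these sections is an isomorphism at each finite stage, and hence in the colimit.

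Let $j'$ be the number of indices $i$ with $n_i\le n_j-2$. The map $\alpha_j$ factors through the subcomplex $P_{\le n_j-1}$, whose quotient by $P^{j'}$ is $\Sigma^{n_j-1}P_{n_j-1}$. After tensoring with $A$, the composite into this quotient is the class of $\partial v_j$ in $\pi_0(A)\otimes_RP_{n_j-1}$, which is zero. So $A\otimes_R\alpha_j$ lifts to a map
\[
\gamma_j\colon\Sigma^{n_j-1}A\longrightarrow A\otimes_RP^{j'}.
\]

\emph{Step 1: the construction.} We construct weighted simplicial rings $\Fp=B_0\to B_1\to\cdots$, weighted $B_j$-modules $C^j$ with $C^0=0$, and triangles of weighted modules
\begin{equation}
\label{cellC}
\Sigma^{n_j-1}B_j\langle e_j\rangle\xrightarrow{\ \xi_j\ }B_j\otimes_{B_{j-1}}C^{j-1}\longrightarrow C^j\longrightarrow .
\end{equation}
At the same time we construct compatible maps of simplicial rings $B_j\to A$, ignoring weights. These come with isomorphisms $A\otimes_{B_j}C^j\simeq A\otimes_RP^j$ that identify the base changes to $A$ of \eqref{cellC} and \eqref{cellP}.

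Suppose this has been done up to $j-1$. The module $C'=B_{j-1}\otimes_{B_{j'}}C^{j'}$ has a finite filtration with quotients $\Sigma^{n_i}B_{j-1}\langle e_i\rangle$ for $i\le j'$. In particular it is perfect. Put
\[
W_j=\Sigma^{n_j-1}\Hom_{B_{j-1}}(C',B_{j-1})\langle e_j\rangle .
\]
This module has a finite filtration with quotients
\begin{equation}
\label{cellW}
\Sigma^{n_j-n_i-1}B_{j-1}\langle e_j-e_i\rangle\qquad(i\le j').
\end{equation}
These are connective, since $n_j-n_i\ge2$. So we can define $B_j=\Sym_{B_{j-1}}W_j$.

For any $B_{j-1}$-algebra $A'$, duality identifies maps $W_j\to A'$ with maps $\Sigma^{n_j-1}A'\to A'\otimes_{B_{j-1}}C'$. The inclusion $W_j\to B_j$ thus yields a weight-preserving map
\[
\tilde\xi_j\colon\Sigma^{n_j-1}B_j\langle e_j\rangle\longrightarrow B_j\otimes_{B_{j-1}}C'.
\]
Let $\xi_j$ be its composite with the map to $B_j\otimes_{B_{j-1}}C^{j-1}$, and let $C^j$ be the cone of $\xi_j$.

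By the same duality and (S1), the map $\gamma_j$ determines a map of $B_{j-1}$-algebras $B_j\to A$ that carries $\tilde\xi_j$ to $\gamma_j$. It therefore carries $\xi_j$ to $A\otimes_R\alpha_j$. Passing to cones completes the induction.

\emph{Step 2: the vanishing.} Apply (S1) and (S2) to the filtrations \eqref{cellW}. By induction on $N$, the weight $\lambda$ component of $B_N$ has a finite filtration whose quotients are tensor products
\[
\bigotimes_{(i,j)}\Sym_{\Fp}^{m_{ij}}(\Sigma^{n_j-n_i-1}\Fp)\qquad\text{with}\quad\sum m_{ij}(e_j-e_i)=\lambda.
\]
Here $(i,j)$ runs over the pairs with $i,j\le N$ and $n_j-n_i\ge2$. Lemma \ref{paths} now gives
\begin{equation}
\label{vanish}
\pi_{n_j-n_i-1}(B_j)_{p(e_j-e_i)}=0\qquad\text{for all }i<j.
\end{equation}

The map $\phi^*\xi_j$ is an element of weight $pe_j$ in $\pi_{n_j-1}$ of the module $\phi^*(B_j\otimes_{B_{j-1}}C^{j-1})$. This module has a finite filtration with quotients $\Sigma^{n_i}B_j\langle pe_i\rangle$ for $i<j$. By \eqref{vanish}, none of these quotients has homotopy in that degree and weight. Hence $\phi^*\xi_j=0$. Base change along $B_j\to A$ and (S4) give $A\otimes_R\phi^*\alpha_j=0$.
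\end{proof}

\section{Proofs of the main results}
\label{proofs}

\subsection*{Proof of Theorem \ref{main1}}
We prove a more general statement. For modules it also extends \cite[Theorem 1.3]{NV}, in which $S$ is assumed to be Koszul. The change of rings in \eqref{change} below is the one used there.

\begin{thm}
\label{relative}
Let $\vphi\colon(R,\mm,k)\to(S,\nn,l)$ be a degree-preserving homomorphism of standard graded algebras, and assume that $\sigma(S)=1$ or $\sigma(S)<\sigma(R)$. Let $M\neq0$ be a finitely generated graded $S$-module, and let $\bsy$ be a finite sequence of linear forms such that $S/(\mm S+\bsy S)$ is artinian. Then the sequence
\[
\reg_R^{\le i}K[\bsy;M]-\reg_R^{\le i}k\qquad(i\ge0)
\]
is bounded.
\end{thm}

\begin{proof}
Put $N=K[\bsy;M]$, $r_i=\reg_R^{\le i}N$ and $s_i=\reg_R^{\le i}k$.

The homology of $K^R\otimes_RN$ is finitely generated over $S$ and is annihilated by $\mm S+\bsy S$. So there is a constant $c$ such that $H_b(K^R\otimes_RN)$ vanishes in degrees above $b+c$, for all $b$. The complex $k\dtensor RN$ is a direct summand of $k\dtensor R(K^R\otimes_RN)$. Hence \eqref{hyper} and \eqref{length} give the upper bound
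\begin{equation}
\label{upper}
r_i\le s_i+c\qquad\text{for all }i\ge0.
\end{equation}

For the lower bound, let $j_0=t_0^S(M)$ and $C=k\dtensor RN$. Each $H_a(C)$ is an $S$-module of finite length with top degree $t_a^R(N)$. There is an isomorphism
\[
C\dtensor Sl\simeq k\dtensor R(N\dtensor Sl).
\]
The complex $N\dtensor Sl$ is a complex of graded $l$-vector spaces with $H_0=M/\nn M$, so it has $l(-j_0)$ as a direct summand. Thus $H_i(C\dtensor Sl)$ contains $\Tor^R_i(k,k)\otimes_kl(-j_0)$. Applying \eqref{hyper} and \eqref{length} over $S$, we obtain
\begin{equation}
\label{change}
t_i^R(k)+j_0\le\max_{a+b=i}\{t_a^R(N)+\sigma(S)\,b\}.
\end{equation}

Put $\delta=\sigma(S)-1$ and fix $i\ge0$. Apply \eqref{change} at an index $i'\le i$ with $s_i=t^R_{i'}(k)-i'$. This gives $a,b\ge0$ with $a+b\le i$ and
\begin{equation}
\label{lower}
s_i+j_0\le r_a+\delta b\le r_i+\delta b.
\end{equation}
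If $\delta=0$, we are done.

Otherwise $\sigma(S)<\sigma(R)$. Proposition \ref{even} provides an even $m$ and a number $w>\delta m$ with $\eps_{m,m+w}\neq0$. By \eqref{periodic} we have $s_i\ge s_a+\lfloor b/m\rfloor w$. Combining this with \eqref{upper} and the first inequality of \eqref{lower} gives
\[
\lfloor b/m\rfloor w+j_0\le c+\delta b.
\]
Since $w/m>\delta$, this forces $b\le b_0$ for a constant $b_0$ independent of $i$. Now \eqref{lower} yields $r_i\ge s_i+j_0-\delta b_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By Theorem \ref{veronese}, we may apply Theorem \ref{relative} to $\widehat\psi\colon R\to R^{(d)}$. This gives the constant $C$. Consequently $\reg_{\widehat\psi}M$ is finite if and only if $\reg_Rk$ is finite. By \cite{AP}, or by Proposition \ref{even}, the latter means that $R$ is Koszul.
\end{proof}

To recover \cite[Theorem 1.2]{NV}, regard a graded $R$-module $M$ as the sum of its Veronese pieces. One then has $\reg_{\widehat\psi}M\le\reg_\psi M$ by \cite[Theorem 5.2]{NV}.

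\subsection*{Proofs of Theorem \ref{main2} and Corollary \ref{main_cor}}

\begin{proof}[Proof of Theorem \ref{main2}]
We first ignore any grading. Let $x_1,\dots,x_n$ be the chosen generators of $\mm$. Form the simplicial $R$-algebra
\[
A=R\dtensor{\Fp[X_1,\dots,X_n]}\Fp,
\]
where $X_i$ maps to $x_i$ in $R$ and to $0$ in $\Fp$. Then $\pi_0A=k$, and the $A$-module $N=A\dtensor RM$ is isomorphic to $K^M$ in $\Dsf(R)$.

Let $P$ be the minimal free resolution of $k$, so that $P_0=R$. By Theorem \ref{free}, the natural map $A\to A\otimes_R\phi^*P$ is a split monomorphism in $\Dsf(A)$. Hence, for every $a$, the map
\begin{align*}
\Hom_{\Dsf(R)}(\Sigma^ak,\up\phi K^M)&\cong\Hom_{\Dsf(A)}(\Sigma^aA\otimes_R\phi^*P,N)\\
&\longrightarrow\Hom_{\Dsf(A)}(\Sigma^aA,N)=H_a(K^M)
\end{align*}
is surjective. In other words, every class in $H_a(\up\phi K^M)$ is the image of $1$ under a morphism $\Sigma^ak\to\up\phi K^M$.

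Choose such a morphism for each element of a $k$-basis of each $H_a(\up\phi K^M)$. Their sum is an isomorphism, which proves the case $e=1$. Restriction along $\phi^{e-1}$ gives the general case.

In the graded case, let $\zeta\in H_a(\up{\phi^e}K^M)$ be homogeneous of degree $j$. By the ungraded statement, there is a chain map $\Sigma^aP\to\up{\phi^e}K^M$ that sends $1$ to a representative of $\zeta$. Its homogeneous component of degree $j$ is a chain map with the same property. Summing these maps over a homogeneous basis gives a graded isomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main_cor}]
(i) The space $H_a(K^M)_m$ has dimension $\beta^Q_{am}(M)$ over $k$. After restriction along $\phi^e$, it has degree $\lfloor m/q\rfloor$ and its dimension is multiplied by $[k:k^q]$. The formula for the Poincar\'e series now follows from Theorem \ref{main2}. Its terms with $a=0$ give
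\[
\reg_R^{\le i}\up{\phi^e}K^M\ge\reg_R^{\le i}k+\lfloor t_0^R(M)/q\rfloor .
\]
On the other hand, the $b$-th term of $K^M$ is a direct sum of copies of $M(-b)$. Each $V_u(M(-b))$ has the form $V_{u'}(M)(-c)$ with $0\le c\le b$. Hence \eqref{hyper} gives $\reg_R^{\le i}\up{\phi^e}K^M\le\reg_R^{\le i}\up{\phi^e}M$.

(ii) Let $\pp$ be a prime ideal. The complex $K^{M_\pp}$ has non-zero homology and lies in the thick subcategory of $\Dsf(R_\pp)$ generated by $M_\pp$. By Theorem \ref{main2}, the residue field of $R_\pp$ therefore lies in the thick subcategory generated by $\up\phi(M_\pp)\cong(\up\phi M)_\pp$. By the local-to-global principle \cite[Corollary 1.10]{BILMP}, an object of $\Dsf^{\mathsf b}(\operatorname{mod}R)$ with this property at every prime is a generator.
\end{proof}

\subsection*{Examples}

\begin{ex}
Let $R=\Fp[x]/(x^n)$ with $n>q$, and put $m=\lceil n/q\rceil$. Through $\phi^e$ we have $R^{(q)}\cong R/(x^m)$. Thus
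\[
t^R_{2s}(R^{(q)})=t^R_{2s}(k)=sn,\qquad t^R_{2s+1}(R^{(q)})=sn+m,\qquad t^R_{2s+1}(k)=sn+1.
\]
The difference in Theorem \ref{main1} is bounded, but it need not be eventually constant.
\end{ex}

\begin{ex}
For $R=\Fp[x,y]/(xy)$, the map $R\to R^{(q)}$ is bijective, as noted in \cite[Section 7]{NV}. So $R^{(q)}$ is free, and the thick subcategory it generates does not contain $k$. Hence Theorem \ref{main1} cannot be deduced from a generation statement like Corollary \ref{main_cor}(ii). A single Veronese piece sees the growth of the shifts of $k$, but not necessarily the growth of its Betti numbers.
\end{ex}

\section{The local case and open questions}
\label{local}

\subsection*{Linearity defect}
Let $(R,\mm,k)$ be a noetherian local ring, and put $G=\gr_\mm R$. A minimal free resolution $F$ of a module or complex $N$ is filtered by the subcomplexes $\Fc^jF$ with $(\Fc^jF)_i=\mm^{j-i}F_i$, where $\mm^s=R$ for $s\le0$. The associated graded complex is the \emph{linear part} of $F$. The number $\lind_RN$ is the supremum of the homological degrees in which the linear part has homology.

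Let $T=R\langle X\rangle$ be the acyclic closure of $k$, and put
\[
E=\Ext_R(k,k)=H(\Hom_R(T,T)).
\]
By \cite[Section 10.2]{Avr}, $E$ is the universal enveloping algebra of the homotopy Lie algebra of $R$, whose elements are represented by chain derivations of $T$. Thus $E$ is a connected cocommutative graded Hopf algebra, and it is generated by primitive elements that are represented by derivations.

The proof below combines Serre's computation of Euler characteristics through associated graded complexes with the transfer for dualizable objects, as in \cite{DP}.

\begin{proof}[Proof of Theorem \ref{main3}]
The linear part of $T$ is the DG algebra $L=G\otimes_k\overline T$, where $\overline T=T/\mm T$. Write $L_i^s=G_s\otimes_k\overline T_i$. The differential maps $L_i^s$ to $L_{i-1}^{s+1}$, and
\[
\Fc^jT/\Fc^{j+1}T=\bigoplus_{i+s=j}L_i^s.
\]
Since $\partial T_1=\mm$, we have $H_0(L)=k$.

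\emph{Step 1: the action of $E$.} A chain map $\theta\colon T\to T$ of degree $-a$ sends $\Fc^jT$ into $\Fc^{j-a}T$. It induces the chain map $1\otimes\overline\theta$ on $L$. As $T$ is minimal, $\overline\theta$ depends only on the homotopy class of $\theta$. So $L$ is a DG $E$-module, with $E^aL_i^s\subseteq L_{i-a}^s$.

We work with DG $E$-modules that are bigraded in this way, with signs governed by $i$. Using $s$ as the cohomological index, they are the same as complexes of graded $E$-modules. The Hopf structure of $E$ makes tensor products and duals over $k$ into such modules. The primitive generators of $E$ act on $L$ by derivations. Hence the unit $\eta\colon k\to L$ and the product $\mu\colon L\otimes_kL\to L$ are $E$-linear.

Composition with the augmentation $T\to k$ identifies $E$, as a right $E$-module, with the graded dual $\overline T^*$. Therefore each $(L^s)^*$ is a finite free right $E$-module, generated by its part with $i=0$.

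\emph{Step 2: the Euler characteristic.} Each $H_i(L)$ is a finitely generated module over $H_0(L)=k$. Since $\lind_Rk<\infty$, the total homology $H(L)$ is finite-dimensional. Choose $J$ such that $\Fc^jT/\Fc^{j+1}T$ is acyclic for all $j>J$, and put
\[
L'=\bigoplus_{i+s\le J}L_i^s.
\]
This is a finite-dimensional DG $E$-submodule of $L$, and the inclusion $\iota\colon L'\to L$ is a quasi-isomorphism.

For $j>J$, the map $H_i(\Fc^jT)\to H_i(\Fc^{J+1}T)$ is bijective. For $j\gg0$, its image lies in $\mm H_i(\Fc^{J+1}T)$ by the Artin--Rees lemma. So $\Fc^{J+1}T$ is acyclic by Nakayama's lemma. Thus $T/\Fc^{J+1}T$ is a bounded complex of finite length modules with homology $k$. Counting lengths gives
\begin{equation}
\label{chi}
\sum_i(-1)^i\dim_kL'_i=1.
\end{equation}

\emph{Step 3: the unit splits.} Since $L'$ is finite-dimensional and $E$ is cocommutative, the coevaluation $\operatorname{coev}\colon k\to L'\otimes_kL'^*$ and the supertrace $\operatorname{tr}\colon L'\otimes_kL'^*\to k$ are morphisms of DG $E$-modules. By \eqref{chi}, their composite is the identity of $k$. Consider the diagram
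\[
L\xrightarrow{1\otimes\operatorname{coev}}L\otimes L'\otimes L'^*
\xrightarrow{\mu(1\otimes\iota)\otimes1}L\otimes L'^*
\xleftarrow[\ \simeq\ ]{\iota\otimes1}L'\otimes L'^*\xrightarrow{\ \operatorname{tr}\ }k.
\]
It defines a morphism $L\to k$ in the derived category of graded $E$-modules. The composite of $\eta$ with the first two arrows is $(\iota\otimes1)\circ\operatorname{coev}$. Hence this morphism is a left inverse of $\eta$.

\emph{Step 4: the complement is zero.} The dual $L^*$ is a complex of graded free right $E$-modules in positions $s\ge0$. By Step 3, the map $\eta^*\colon L^*\to k$ has a section in the derived category. Let $\Phi$ be the minimal graded free resolution of $k$ over $E$. We obtain chain maps $\Phi\to L^*\to\Phi$ whose composite lifts the identity of $k$. By minimality this composite is bijective, so $L^*\cong\Phi\oplus C$ for some complex $C$.

Suppose $C\neq0$, and let $s$ be the first position with $C_s\neq0$. Being a direct summand of $(L^s)^*$, the module $C_s$ contains a non-zero element with $i=0$. This element is a cycle by the choice of $s$. It is not a boundary, because the differential of $L^*$ raises $i$. Together with the homology of $\Phi$, this gives $\dim_kH_0(L)\ge2$, a contradiction.

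Hence $L^*\cong\Phi$. So $H(L)=k$, that is, $\lind_Rk=0$.
\end{proof}

Theorems \ref{main2} and \ref{main3} together give a Frobenius characterization of Koszul local rings.

\begin{cor}
\label{local_cor}
Let $(R,\mm,k)$ be an $F$-finite noetherian local ring, $M\neq0$ a finitely generated $R$-module, and $e\ge1$. Then
\[
\lind_R\up{\phi^e}K^M=
\begin{cases}
\edim R-\depth M&\text{if $R$ is Koszul},\\
\infty&\text{otherwise}.
\end{cases}
\]
\end{cor}

\begin{proof}
By Theorem \ref{main2}, the minimal free resolution of $\up{\phi^e}K^M$ is a finite direct sum of complexes $\Sigma^aT$, where $a$ runs over the degrees with $H_a(K^M)\neq0$. The largest such $a$ is $\edim R-\depth M$. So the linearity defect equals $\lind_Rk+\edim R-\depth M$. Now apply Theorem \ref{main3}.
\end{proof}

\subsection*{Final remarks}
Two questions from \cite{NV} are not settled here. The first, \cite[Question 7.5]{NV}, concerns contracting endomorphisms that have no order. Such maps do not land in a Veronese subring, so Theorem \ref{veronese} does not apply to them. The second is \cite[Question 7.6]{NV}. By Theorem \ref{main3}, it is equivalent to the following.

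\begin{quest}
Let $R$ be an $F$-finite noetherian local ring with $\lind_R\up{\phi^e}R<\infty$ for some $e\ge1$. Must $R$ be Koszul?
\end{quest}

Corollary \ref{local_cor} gives a positive answer with $K^R$ in place of $R$. The complex $\up{\phi^e}K^R$ is built from $\up{\phi^e}R$ by taking cones of maps that in general are not multiplications by scalars. We do not know whether these cones preserve finiteness of the linearity defect.

\begin{thebibliography}{99}

\bibitem{AM1} R. Ahangari Maleki, \emph{Linearity defect of the residue field of short local rings}, arXiv preprint.

\bibitem{AM2} R. Ahangari Maleki, \emph{Rate and syzygies of modules over Veronese subrings}, Comm. Algebra \textbf{45} (2017), 514--520.

\bibitem{Avr} L. L. Avramov, \emph{Infinite free resolutions}, Six lectures on commutative algebra, Progr. Math. 166, Birkh\"auser, 1998, 1--118.

\bibitem{AE} L. L. Avramov and D. Eisenbud, \emph{Regularity of modules over a Koszul algebra}, J. Algebra \textbf{153} (1992), 85--90.

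\bibitem{AHIY} L. L. Avramov, M. Hochster, S. B. Iyengar and Y. Yao, \emph{Homological invariants of modules over contracting endomorphisms}, Math. Ann. \textbf{353} (2012), 275--291.

\bibitem{AIM} L. L. Avramov, S. B. Iyengar and C. Miller, \emph{Homology over local homomorphisms}, Amer. J. Math. \textbf{128} (2006), 23--90.

\bibitem{AP} L. L. Avramov and I. Peeva, \emph{Finite regularity and Koszul algebras}, Amer. J. Math. \textbf{123} (2001), 275--281.

\bibitem{B} J. Backelin, \emph{On the rates of growth of the homologies of Veronese subrings}, Lecture Notes in Math. 1183, Springer, 1986, 79--100.

\bibitem{BF} J. Backelin and R. Fr\"oberg, \emph{Koszul algebras, Veronese subrings and rings with linear resolutions}, Rev. Roumaine Math. Pures Appl. \textbf{30} (1985), 85--97.

\bibitem{BILMP} M. R. Ballard, S. B. Iyengar, P. Lank, A. Mukhopadhyay and J. Pollitz, \emph{High Frobenius pushforwards generate the bounded derived category}, Forum Math. Sigma \textbf{14} (2026), Paper No. e12.

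\bibitem{BBST} B. Bhatt, M. Blickle, K. Schwede and K. Tucker, \emph{$F$-finite schemes have a dualizing complex}, arXiv:2604.20005.

\bibitem{BS} B. Bhatt and P. Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. \textbf{209} (2017), 329--423.

\bibitem{BCR} W. Bruns, A. Conca and T. R\"omer, \emph{Koszul homology and syzygies of Veronese subalgebras}, Math. Ann. \textbf{351} (2011), 761--779.

\bibitem{DP} A. Dold and D. Puppe, \emph{Duality, trace, and transfer}, Proceedings of the International Conference on Geometric Topology (Warsaw, 1978), PWN, 1980, 81--102.

\bibitem{HI} J. Herzog and S. B. Iyengar, \emph{Koszul modules}, J. Pure Appl. Algebra \textbf{201} (2005), 154--188.

\bibitem{I} L. Illusie, \emph{Complexe cotangent et d\'eformations I}, Lecture Notes in Math. 239, Springer, 1971.

\bibitem{K} E. Kunz, \emph{Characterizations of regular local rings of characteristic $p$}, Amer. J. Math. \textbf{91} (1969), 772--784.

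\bibitem{LSV} D. Limbu, L. M. \c{S}ega and A. Vraciu, \emph{A study of maximal shifts in the minimal graded free resolution of the residue field}, arXiv:2606.07456.

\bibitem{L} J. Lurie, \emph{Spectral algebraic geometry}, book manuscript, 2018.

\bibitem{NV} H. D. Nguyen and T. Vu, \emph{Regularity over homomorphisms and a Frobenius characterization of Koszul algebras}, arXiv:1303.5160.

\bibitem{Rod} A. G. Rodicio, \emph{On a result of Avramov}, Manuscripta Math. \textbf{62} (1988), 181--185.

\bibitem{S} L. M. \c{S}ega, \emph{On the linearity defect of the residue field}, J. Algebra \textbf{384} (2013), 276--290.

\end{thebibliography}

\end{document}
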